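\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmmain}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\R^n}
\newcommand{\Kn}{\mathcal{K}^n}
\newcommand{\Ko}{\mathcal{K}^n_o}
\newcommand{\Ke}{\mathcal{K}^n_e}
\newcommand{\Kc}{\mathcal{K}^n_c}
\newcommand{\Po}{\mathcal{P}^n_o}
\newcommand{\Pe}{\mathcal{P}^n_e}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hm}{\mathcal{H}}
\newcommand{\oZ}{\operatorname{Z}}
\newcommand{\oY}{\operatorname{Y}}
\newcommand{\oz}{\operatorname{z}}
\newcommand{\SLn}{\operatorname{SL}(n)}
\newcommand{\GLn}{\operatorname{GL}(n)}
\newcommand{\SOn}{\operatorname{SO}(n)}
\newcommand{\bd}{\operatorname{bd}}
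\newcommand{\conv}{\operatorname{conv}}
\renewcommand{\d}{\,\mathrm{d}}

\begin{document}
\title{The Centro-Affine Hadwiger Theorem on\\ Symmetric Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The upper semicontinuous, $\SLn$ invariant valuations on origin-symmetric convex bodies are classified in every dimension $n\geq 2$. They are the combinations of a constant, volume, polar volume, and an Orlicz affine surface area. To this end, it is shown that every valuation on origin-symmetric bodies, with no regularity or invariance assumed, has a unique even extension to the convex bodies that contain the origin in their interiors. Further consequences are a classification on symmetric polytopes and Hadwiger's theorem on centrally symmetric convex sets. A dual formulation characterizes centro-affine surface area among the isometric invariants of normed spaces.
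\end{abstract}

{\small\tableofcontents}

\section{Introduction}
\label{se:intro}

\paragraph{Centro-Affine Functionals}
Throughout, $n\geq 2$. Let $\Kn$ be the space of non-empty, compact, convex sets in $\Rn$ with the Hausdorff metric, and let $\Ko$ consist of those that contain the origin in their interiors. The volume $V_n(K)$ of $K\in\Ko$ and the volume $V_n(K^\circ)$ of its \emph{polar body} do not change under $\SLn$. The same is true of the \emph{Orlicz affine surface areas}
\[
\Omega_\phi(K)=\int_{\bd K}\phi\left(\frac{\kappa(K,x)}{\langle x,\nu(x)\rangle^{n+1}}\right)\langle x,\nu(x)\rangle\d\hm^{n-1}(x).
\]
Here $\nu(x)$ is the outer unit normal and $\kappa(K,x)$ the generalized Gauss curvature, both of which exist almost everywhere. The function $\phi\colon[0,\infty)\to[0,\infty)$ is \emph{admissible}, by which we mean that it is concave with $\lim_{t\to 0^+}\phi(t)=\lim_{t\to\infty}\phi(t)/t=0$. Powers of $t$ give the $L_p$ affine surface areas with $p>0$, and $\phi(t)=\sqrt t$ gives the \emph{centro-affine surface area} $\Omega_c$.

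\paragraph{Valuations}
A map $\oZ$ from a class $\cC\subseteq\Kn$ to a real vector space is a \emph{valuation} if
\begin{equation}
\label{eq:val}
\oZ(K\cup L)+\oZ(K\cap L)=\oZ(K)+\oZ(L)
\end{equation}
whenever all four sets belong to $\cC$. It is \emph{even} if $\oZ(-K)=\oZ(K)$ for all $K$. The basic Euclidean classification results are the following \cite{hadwiger,hadwiger_schneider}.

\begin{theorem}[Hadwiger; Hadwiger--Schneider]
\label{thm:hadwiger}
The continuous, translation and $\SOn$ invariant valuations $\Kn\to\R$ are the linear combinations of the intrinsic volumes $V_0,\ldots,V_n$. Every continuous, translation invariant, $\SOn$ equivariant valuation $\Kn\to\Rn$ vanishes.
\end{theorem}

The centro-affine theory begins with Ludwig's work \cite{ludwig} on the class $\Po$ of polytopes in $\Ko$. Her homogeneity assumption was removed in \cite{hp_hadwiger,hp_moments}.

\begin{theorem}[Haberl--Parapatits]
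\label{thm:hp}
The Borel measurable, $\SLn$ invariant valuations $\Po\to\R$ are the maps $P\mapsto c_0+c_1V_n(P)+c_2V_n(P^\circ)$ with $c_0,c_1,c_2\in\R$.
\end{theorem}

The valuations that polytopes do not detect were determined in \cite{ludwig_reitzner}.

\begin{theorem}[Ludwig--Reitzner]
\label{thm:lr}
The upper semicontinuous, $\SLn$ invariant valuations $\Ko\to\R$ that vanish on $\Po$ are the maps $\Omega_\phi$ with admissible $\phi$.
\end{theorem}

Together, these two results form the \emph{centro-affine Hadwiger theorem} on $\Ko$. For tensor-valued versions see \cite{hp_moments,zeng_cheng}. Hadwiger's theorem itself has recently been established on polytopes \cite{knoerr_polytopes} and on the sphere \cite{knoerr_sphere,wang_wu}.

\paragraph{Symmetric Bodies}
In the geometry of normed spaces, the functionals above are evaluated on unit balls, that is, on
\[
\Ke=\{K\in\Ko: K=-K\}\qquad\text{and}\qquad\Pe=\Ke\cap\Po .
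\]
This leads to the problem of classifying the $\SLn$ invariant valuations on $\Ke$. It is not a special case of the problem on $\Ko$, since \eqref{eq:val} and semicontinuity are now assumed only for symmetric bodies. The known proofs work with simplices and general double pyramids, and cut with one half-space at a time. None of this is possible within $\Ke$. To our knowledge, the problem has remained open in every dimension, even for continuous valuations.

Our first result shows that no additivity is lost by the restriction to symmetric bodies.

\begin{thmmain}
\label{thm:ext}
Every valuation $\oZ$ on $\Ke$ with values in a real vector space has a unique extension to an even valuation $\widehat{\oZ}$ on $\Ko$. If $\oZ$ is continuous or Borel measurable, with values in a finite-dimensional space, then so is $\widehat{\oZ}$. The same statements hold for $\Pe$ and $\Po$.
\end{thmmain}

\noindent
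Evenness is needed for uniqueness, because odd valuations vanish on $\Ke$. Uniqueness implies that the extension commutes with $\GLn$ and with linear maps of the target space. It therefore preserves invariance and equivariance. For continuous, translation invariant valuations on $\Kn$, the uniqueness statement is due to Klain \cite{klain}.

By Theorem~\ref{thm:ext} and Theorem~\ref{thm:hp}, we have at once the classification on symmetric polytopes.

\begin{thmmain}
\label{thm:poly}
A map $\oZ\colon\Pe\to\R$ is a Borel measurable, $\SLn$ invariant valuation, if and only if there are $c_0,c_1,c_2\in\R$ with
\[
\oZ(P)=c_0+c_1V_n(P)+c_2V_n(P^\circ)
\]
for every $P\in\Pe$.
\end{thmmain}

Our main result solves the problem on $\Ke$.

\begin{thmmain}
\label{thm:main}
A map $\oZ\colon\Ke\to\R$ is an upper semicontinuous, $\SLn$ invariant valuation, if and only if there are $c_0,c_1,c_2\in\R$ and an admissible $\phi$ with
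\[
\oZ(K)=c_0+c_1V_n(K)+c_2V_n(K^\circ)+\Omega_\phi(K)
\]
for every $K\in\Ke$.
\end{thmmain}

\noindent
This does not follow formally from Theorem~\ref{thm:ext}. The formula for $\widehat{\oZ}$ contains values of $\oZ$ with both signs, so its semicontinuity requires a separate proof.

Lastly, let $\Kc$ be the class of all centrally symmetric sets in $\Kn$, with arbitrary center and dimension.

\begin{thmmain}
\label{thm:euclid}
A map $\oZ\colon\Kc\to\R$ is a continuous, translation and $\SOn$ invariant valuation, if and only if it is a linear combination of $V_0,\ldots,V_n$.
\end{thmmain}

\noindent
The vectorial part of Theorem~\ref{thm:hadwiger} enters the proof. Without rotation invariance, a continuous, translation invariant valuation on $\Kc$ need not have a translation invariant extension to $\Kn$ (see Remark~\ref{re:translation}).

\medskip

The idea behind Theorem~\ref{thm:ext} resembles a step in the proof of the vectorial Hadwiger theorem on convex functions of Mouamine and Mussnig \cite[Section 6.1]{mouamine_mussnig}. Their valuations vanish on radially symmetric functions. To retrieve them, they keep a symmetric function on one half-space, continue it differently on the other, and use that the valuations act locally. Our construction goes in the opposite direction: we keep an arbitrary support function on one half-space and continue it so that it becomes symmetric. The locality we need is an elementary counterpart of Knoerr's description of supports \cite{knoerr_support}, which is also a key tool in \cite{mouamine_mussnig}.

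For Theorem~\ref{thm:main} we combine two further known techniques. One is the packing of unimodular copies of a boundary piece near a polytope, as in the work of Ludwig and Reitzner \cite{ludwig_reitzner_1999,ludwig_reitzner}. The other is the covering by Macbeath regions \cite{elr}.

\paragraph{Overview of This Article}
Section~\ref{se:dual} restates the results for norms, and Section~\ref{se:prelim} contains preliminaries. The extension is constructed in Section~\ref{se:existence}. In Section~\ref{se:flat} we show that the extensions relevant to Theorem~\ref{thm:main} vanish on bodies with few extreme points. Theorem~\ref{thm:main} and Theorem~\ref{thm:euclid} are proved in Section~\ref{se:char}.

\section{Dual Results}
\label{se:dual}
Let $h_K$ denote the support function of $K$. The \emph{gauge} of $K\in\Ko$ is $h_{K^\circ}$, and the gauges of the bodies in $\Ke$ are the norms on $\Rn$. Intersections and unions of bodies correspond to pointwise maxima $f\vee g$ and minima $f\wedge g$ of gauges. Hence a valuation on $\Ke$ is the same as a functional on norms with
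\[
\oZ(f\vee g)+\oZ(f\wedge g)=\oZ(f)+\oZ(g)
\]
whenever $f$, $g$, and $f\wedge g$ are norms. Hausdorff convergence becomes pointwise convergence. A $\GLn$ invariant functional is an isometric invariant of $n$-dimensional normed spaces.

\begin{theorem}
\label{thm:norms}
The upper semicontinuous, $\GLn$ invariant, real-valued valuations on the norms on $\Rn$ are the maps $f\mapsto c_0+c\,\Omega_c(\{f\leq 1\})$ with $c_0\in\R$ and $c\geq0$.
\end{theorem}

\noindent
To deduce this, evaluate the representation in Theorem~\ref{thm:main} on the Euclidean balls $rB^n$. The value is independent of $r$, so $c_1+c_2t+n\phi(t)$ is a multiple of $\sqrt t$. Admissibility forces $c_1=c_2=0$. Conversely, $\Omega_c$ is $\GLn$ invariant.

\section{Preliminaries}
\label{se:prelim}
Standard facts on convex bodies are taken from \cite{schneider}. We write $K\vee L=\conv(K\cup L)$, so that $h_{K\vee L}=h_K\vee h_L$.

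\subsection{Locality of Valuations}
If $K,L,K\cup L\in\Kn$, then $h_{K\cap L}=h_K\wedge h_L$. We recall the well-known converse.

\begin{lemma}
\label{le:min}
If $K,L\in\Kn$ and $h_K\wedge h_L$ is convex, then $K\cup L$ is convex.
\end{lemma}
\begin{proof}
Otherwise, after a translation, the origin lies in $K\vee L$ but not in $K\cup L$. Choose $u,v$ with $h_K(u)<0$ and $h_L(v)<0$. By convexity of $h_K\wedge h_L$, the open sets $\{h_K<0\}$ and $\{h_L<0\}$ cover the segment $[u,v]$. They therefore intersect, contrary to $h_{K\vee L}\geq0$.
\end{proof}

Thus valuations on bodies can be treated as valuations on support functions. For fixed $M\in\Kn$, the operations $K\mapsto K\vee M$ and $K\mapsto K+M$ commute with maxima and minima of support functions. Composing a valuation with either of them gives a valuation.

\begin{lemma}
\label{le:local}
Let $\oZ$ be a valuation on a class of support functions that is closed under $\vee$. If $h$, $h'$, $h\vee b$, and $h'\vee b$ belong to the class and $h\wedge b=h'\wedge b$, then
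\[
\oZ(h\vee b)-\oZ(h)=\oZ(h'\vee b)-\oZ(h').
\]
\end{lemma}
\begin{proof}
Put $h''=h\vee h'$. Then $h''\wedge b=h\wedge b$, and so $(h\vee b)\wedge h''=h$. Since $(h\vee b)\vee h''=h''\vee b$, the left side equals $\oZ(h''\vee b)-\oZ(h'')$. By symmetry, so does the right side.
\end{proof}

\begin{lemma}
\label{le:chip}
Let $\Psi$ be a valuation on $\Ko$. If $K'\subseteq K$ and $M'\subseteq M$ are bodies in $\Ko$ with $K\setminus K'=M\setminus M'$, then $\Psi(K)-\Psi(K')=\Psi(M)-\Psi(M')$.
\end{lemma}
\begin{proof}
The bodies $K'$ and $K\cap M$ have union $K$ and intersection $K'\cap M'$. Hence the left side equals $\Psi(K\cap M)-\Psi(K'\cap M')$, and likewise the right side.
\end{proof}

We also use that every valuation on the class of all polytopes, with value $0$ on the empty set, satisfies the inclusion--exclusion formula whenever a polytope is a finite union of polytopes \cite[Section 6.2]{schneider}.

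\subsection{Macbeath Regions}
\label{se:macbeath}
Fix $L\in\Ko$ with gauge $g$. For $\eta\in(0,1)$ put $L_\eta=(1+\eta)L$, and for $x$ in the interior of $L_\eta$ let
\[
A(x)=(L_\eta-x)\cap(x-L_\eta).
\]
If $y\in x+\tau A(x)$ with $0<\tau<1$, then
\begin{equation}
\label{eq:compare}
(1-\tau)A(x)\subseteq A(y)\subseteq(1+\tau)A(x).
\end{equation}
The first inclusion follows from the convexity of $A(x)$. For the second, write $y=x+\tau a$ and note that $x\pm b/(1+\tau)$ is a convex combination of $y\pm b$ and $x-a$.

Now let $x\in\bd L$ and choose $\xi_x\in L^\circ$ with $\langle\xi_x,x\rangle=1$. The set $A(x)$ contains $\pm\eta x$ and $\eta(L\cap-L)$, and $|\langle\xi_x,\cdot\rangle|\leq\eta$ on $A(x)$. By Auerbach's lemma there is an origin-symmetric parallelepiped $W_x\subset\xi_x^\perp$ with $W_x\subseteq A(x)\cap\xi_x^\perp\subseteq nW_x$. It follows that
\begin{equation}
\label{eq:shape}
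[-\eta x,\eta x]\vee W_x\subseteq A(x)\subseteq[-\eta x,\eta x]+2nW_x.
\end{equation}
We write points as $tx+z$ with $z\in\xi_x^\perp$, and denote by $\|\cdot\|_x$ the norm on $\xi_x^\perp$ with unit ball $W_x$. Since $x+W_x\subset L_\eta$, convexity gives
\begin{equation}
\label{eq:gauge}
t\leq g(tx+z)\leq t+\eta\|z\|_x\qquad\text{for }\|z\|_x\leq t.
\end{equation}
Let $U_x(\tau)=\{tx+z:\|z\|_x<\tau t\}$. These cones are comparable to the Macbeath regions: for $0<\tau\leq\frac12$,
\begin{equation}
\label{eq:cones}
x+\tau A(x)\subset U_x(5n\tau)\qquad\text{and}\qquad U_x(\tau)\cap\bd L\subset x+2\tau A(x).
\end{equation}
The first inclusion follows from \eqref{eq:shape}. For the second, a point $t(x+w)\in\bd L$ with $t>0$ and $\|w\|_x<\tau$ has $1-\tau\eta\leq t\leq1$ by \eqref{eq:gauge}. Hence both $(t-1)x$ and $tw$ lie in $\tau A(x)$.

\section{Existence}
\label{se:existence}
In this section we identify bodies with their support functions. Let $\cC$ be $\Ko$ or $\Po$, and for $0<r<R$ put
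\[
\cC(r,R)=\{K\in\cC: rB^n\subseteq K\subseteq RB^n\}.
\]
We first split a valuation into finitely many parts, each of which depends only on the support function in a narrow double cone. We then extend each part by gluing.

\subsection{Gluing Across a Hyperplane}
\begin{lemma}
\label{le:chain}
There are $P_0,\ldots,P_N\in\Pe$ and non-zero $m_1,\ldots,m_N\in\Rn$ with
\[
P_0\subseteq rB^n,\qquad P_j=P_{j-1}\vee[-m_j,m_j],\qquad RB^n\subseteq P_N\subseteq 3RB^n,
\]
such that every $u$ in the cone $\Gamma_j=\{u:\langle m_j,u\rangle>h_{P_{j-1}}(u)\}$ has distance at most $r|u|/(3R)$ from the line $\R m_j$.
\end{lemma}
\begin{proof}
Choose $\lambda\in(0,1)$ with $3R\sqrt{1-\lambda^4}\leq r$, and $Q\in\Pe$ with $\lambda B^n\subseteq Q\subseteq B^n$. Put $t_l=r\lambda^{-l}$. Start with $t_0Q$, and pass from $t_lQ$ to $t_{l+1}Q$ by adding one pair of opposite vertices at a time. Stop at the first $l$ with $\lambda t_l\geq R$. Then $t_l\leq R\lambda^{-2}\leq3R$.

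If $t_lQ\subseteq P_{j-1}$ and $m_j\in t_{l+1}Q$, then every $u\in\Gamma_j$ satisfies $\langle m_j,u\rangle>\lambda t_l|u|\geq\lambda^2|m_j||u|$. This gives the bound on the distance.
\end{proof}

For each $j$ choose an origin-symmetric polytope $D_j\subset m_j^\perp$ with $2RB^n\cap m_j^\perp\subseteq D_j\subset 3RB^n$. For $h\in\cC(r,R)$ define
\[
G_jh(u)=\begin{cases}(h\vee h_{D_j})(u)&\text{if }\langle m_j,u\rangle\geq0,\\ (h\vee h_{D_j})(-u)&\text{if }\langle m_j,u\rangle<0.\end{cases}
\]

\begin{lemma}
\label{le:glue}
The function $G_jh$ is the support function of an origin-symmetric body in $\cC(r,3R)$, and $G_jh=h$ on $\Gamma_j$. The map $G_j$ is continuous and commutes with $\vee$ and $\wedge$.
\end{lemma}
\begin{proof}
Near every non-zero point of $m_j^\perp$ we have $h(\pm u)\leq R|u|<h_{D_j}(u)$, so $G_jh=h_{D_j}$ there. Hence $G_jh$ is even, continuous, positively homogeneous, and locally convex away from the origin. It is therefore convex on every line that misses the origin, and on all lines by continuity. It is piecewise linear if $h$ is, and $r|u|\leq G_jh(u)\leq3R|u|$.

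For $u\in\Gamma_j$ we have $\langle m_j,u\rangle>0$, and Lemma~\ref{le:chain} gives $h_{D_j}(u)\leq r|u|\leq h(u)$. So $G_jh(u)=h(u)$. The last assertion is clear from the pointwise definition.
\end{proof}

\subsection{Retrieving an Even Valuation}
Write $b_j=h_{P_j}$. Let $\oZ$ be a valuation on the origin-symmetric bodies in $\cC$, and put
\[
\Delta_j\oZ(h)=\oZ(h\vee b_j)-\oZ(h\vee b_{j-1}).
\]
For $K\in\cC(r,R)$ define
\begin{equation}
\label{eq:formula}
\oZ_{r,R}(K)=\oZ(P_N)-\frac12\sum_{j=1}^N\big(\Delta_j\oZ(G_jh_K)+\Delta_j\oZ(G_jh_{-K})\big).
\end{equation}

\begin{proposition}
\label{prop:formula}
The map $\oZ_{r,R}$ is an even valuation on $\cC(r,R)$ that agrees with $\oZ$ on origin-symmetric bodies. Conversely, if $\Psi$ is an even valuation on $\cC(r,3R)$ that agrees with $\oZ$ on origin-symmetric bodies, then $\Psi=\oZ_{r,R}$ on $\cC(r,R)$.
\end{proposition}
\begin{proof}
The maps $h\mapsto G_jh\vee b_i$ commute with $\vee$ and $\wedge$. So $\oZ_{r,R}$ is a valuation, and it is even by construction.

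Let $K=-K$ and $h=h_K$. Then $G_jh=h$ on $\Gamma_j\cup-\Gamma_j$, while $b_j=b_{j-1}$ outside this set. Therefore
\[
(G_jh\vee b_{j-1})\wedge b_j=(h\vee b_{j-1})\wedge b_j,
\]
and Lemma~\ref{le:local} gives $\Delta_j\oZ(G_jh)=\Delta_j\oZ(h)$. Since $P_0\subseteq K\subseteq P_N$, the sum of the terms $\Delta_j\oZ(h)$ is $\oZ(P_N)-\oZ(K)$. Thus $\oZ_{r,R}(K)=\oZ(K)$.

For the converse, put $b_j^\pm=b_{j-1}\vee\langle\pm m_j,\cdot\rangle$ and
\[
\Delta_j^\pm(h)=\Psi(h\vee b_j^\pm)-\Psi(h\vee b_{j-1})
\]
for $h\in\cC(r,3R)$. We have $b_j^+\vee b_j^-=b_j$ and $b_j^+\wedge b_j^-=b_{j-1}$. The valuation property and evenness give
\[
\Delta_j\Psi(h)=\Delta_j^+(h)+\Delta_j^-(h)\qquad\text{and}\qquad\Delta_j^-(h_K)=\Delta_j^+(h_{-K}).
\]
In particular, $\Delta_j^+=\frac12\Delta_j\oZ$ on origin-symmetric bodies.

Now let $K\in\cC(r,R)$ be arbitrary. Since $G_jh_K=h_K$ on $\Gamma_j$ and $b_j^+=b_{j-1}$ outside $\Gamma_j$, Lemma~\ref{le:local} shows that
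\[
\Delta_j^+(h_K)=\Delta_j^+(G_jh_K)=\tfrac12\Delta_j\oZ(G_jh_K).
\]
Inserting this, for $K$ and for $-K$, into $\Psi(K)=\Psi(P_N)-\sum_j\Delta_j\Psi(h_K)$ gives \eqref{eq:formula}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ext}}
For $k\geq1$ let $\oZ_k$ be the map \eqref{eq:formula} with $r=3^{-k}$ and $R=3^k$. By Proposition~\ref{prop:formula}, $\oZ_{k+1}$ extends $\oZ_k$. These maps therefore define an even valuation $\widehat{\oZ}$ on $\cC$ that extends $\oZ$. The same proposition shows that it is the only one.

Every body in $\cC$ has a neighborhood in some $\cC(3^{-k},3^k)$. On this set, $\widehat{\oZ}$ is a finite linear combination of compositions of $\oZ$ with continuous maps. So continuity and Borel measurability are preserved.\qed

\section{Bodies with Few Extreme Points}
\label{se:flat}
Throughout this section, $\oZ\colon\Ke\to\R$ is an upper semicontinuous, $\SLn$ invariant valuation that vanishes on $\Pe$. Since $\Pe$ is dense in $\Ke$, we have $\oZ\geq0$. By the uniqueness in Theorem~\ref{thm:ext}, the extension $\Psi=\widehat{\oZ}$ is $\SLn$ invariant and vanishes on $\Po$. We prove the following.

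\begin{proposition}
\label{prop:flat}
If the set of extreme points of $L\in\Ko$ has $\hm^{n-1}$ measure zero, then $\Psi(L)=0$.
\end{proposition}

This would follow from Theorem~\ref{thm:lr} if $\Psi$ were known to be semicontinuous. We may use semicontinuity only on $\Ke$. For a gauge $f$, we write $\Psi[f]=\Psi(\{f\leq1\})$, and similarly $\oZ[f]$.

\subsection{Packing}
Write points as $(z,t)\in\R^{n-1}\times\R$. Fix $C\geq1$ and let $s,\sigma\in(0,C]$. We call a gauge $f$ an \emph{$(s,\sigma)$-piece} if there are a piecewise linear gauge $\rho\leq f$, sublinear functions $\rho'\leq f'$ with $\rho'$ piecewise linear, and a cone $U\subseteq\{|z|<Cst\}$ such that:
\begin{itemize}
\item[(P1)] $\rho'=\rho$ and $f'=f$ on $U$, while $f=\rho$ and $f'=\rho'$ outside $U$;
\item[(P2)] $\rho'$ and $f'$ are suprema of linear functions $\alpha t+\langle\zeta,z\rangle$ with $|\alpha-1|\leq Cs\sigma$ and $|\zeta|\leq C\sigma$.
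\end{itemize}
So the body $\{f\leq1\}$ differs from a polytope only in a region of width about $s$, in which the normals vary by about $\sigma$.

\begin{lemma}
\label{le:packing}
For every $\varepsilon>0$ there are $c_\varepsilon,\eta_\varepsilon>0$, depending also on $\oZ$ and $C$, such that
\[
0\leq\Psi[f]\leq\varepsilon\max\{s,\sigma\}^{n-1}+c_\varepsilon\min\{s,\sigma\}^{n-1}
\]
for every $(s,\sigma)$-piece $f$ with $s\sigma\leq\eta_\varepsilon$.
\end{lemma}
\begin{proof}
Put
\[
\theta=\sqrt{s\sigma},\qquad k=\sigma/s,\qquad\beta=\min\{\sqrt k,1/\sqrt k\}.
\]
We assume that $\theta$ is small. The constants $c$ and $C_i$ below depend only on $n$ and $C$.

We first work in the coordinates $(w,t)$ with $w=\sqrt k\,z$, and measure angles in these coordinates. Then $U$ lies within the angle $C\theta$ of $e_n$. The linear functions in (P2) become $\alpha t+\langle\zeta',w\rangle$ with $|\alpha-1|\leq C\theta^2$ and $|\zeta'|\leq C\theta$. At a unit vector with angle $\gamma\in[0,\pi]$ to $e_n$, they differ from $\cos\gamma$ by at most $C(\theta^2+\theta\gamma)$. Since $1-\gamma^2/2\leq\cos\gamma\leq1-\gamma^2/5$, there are $C_1,C_2$ such that, on the unit sphere,
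\begin{equation}
\label{eq:dominate}
\rho'\geq1-C_1\theta^2\quad\text{on }U,\qquad f'<1-C_1\theta^2\quad\text{where }\gamma\geq C_2\theta.
\end{equation}

Choose a maximal set of unit vectors $v_1,\ldots,v_N$ within the angle $\beta$ of $e_n$ that have mutual angles at least $(C+C_2)\theta$. The caps of radius $(C+C_2)\theta$ about these vectors cover the cap of radius $\beta$. Hence
\begin{equation}
\label{eq:number}
N\geq c\,(\beta/\theta)^{n-1}=c\max\{s,\sigma\}^{-(n-1)}.
\end{equation}
Let $\vartheta_j$ be the rotation that takes $e_n$ to $v_j$ and fixes all vectors orthogonal to both, and put $\vartheta_{N+j}=-\vartheta_j$. In the original coordinates these maps lie in $\pm\SLn$, so they preserve $\Psi$. For $1\leq j\leq2N$ let
\[
\rho_j'=\rho'\circ\vartheta_j^{-1},\qquad f_j'=f'\circ\vartheta_j^{-1},\qquad U_j=\vartheta_jU.
\]
As $\beta\leq1$ and $\theta$ is small, all $2N$ vectors $\pm v_j$ have mutual angles at least $(C+C_2)\theta$. By \eqref{eq:dominate},
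\begin{equation}
\label{eq:separate}
\rho_j'\geq(1-C_1\theta^2)|t|\quad\text{and}\quad\rho_j'>f_l'\qquad\text{on }U_j,\text{ for }l\neq j.
\end{equation}

On $U_j$ we have $|w|=O(\beta+\theta)|t|$. The linear functions defining $f_j'$ have $t$-coefficient $\pm1+O(\beta^2+\theta^2)$ and $w$-coefficient $O(\beta+\theta)$. In the coordinates $(z,t)$ this reads
\begin{align}
|z|&\leq C_3\big(\min\{1,1/k\}+s\big)|t|&&\text{on }U_j,\label{eq:where}\\
f_j'&\leq\big(1+C_3(\beta^2+\theta^2)\big)|t|+C_3\big(\min\{1,k\}+\sigma\big)|z|&&\text{on }\Rn.\label{eq:upper}
\end{align}

Suppose that $b$ is a piecewise linear norm with $b\leq(1-C_1\theta^2)|t|$ on every $U_j$. Then
\[
F_0=b\vee\max\nolimits_j\rho_j'\qquad\text{and}\qquad F=b\vee\max\nolimits_jf_j'
\]
are norms, and $\Psi[F_0]=0$. Pass from $F_0$ to $F$ by replacing one $\rho_j'$ with $f_j'$ at a time. By (P1) and \eqref{eq:separate}, the $j$th step changes the gauge only on $U_j$, where it goes from $\rho\circ\vartheta_j^{-1}$ to $f\circ\vartheta_j^{-1}$. By Lemma~\ref{le:chip}, the value of $\Psi$ changes by $\Psi[f]-\Psi[\rho]=\Psi[f]$. Therefore
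\begin{equation}
\label{eq:packed}
2N\,\Psi[f]=\oZ[F]\geq0.
\end{equation}

We use two choices of $b$. The first is $b=\max\{(1-C_1\theta^2)|t|,\|z\|_\infty/C_4\}$, which is allowed by \eqref{eq:where} if $C_4$ is large. By \eqref{eq:upper}, the resulting bodies $\{F\leq1\}$ lie in a fixed compact subset of $\Ke$, on which $\oZ$ is bounded. If $\theta\to0$ and $k\to0$, then $\sigma=\theta\sqrt k\to0$, and $F$ tends to $\max\{|t|,\|z\|_\infty/C_4\}$.

The second choice is used for large $k$. Put $C_5=\sqrt n\,C_3(1+C)$ and
\[
b=\big(1-C_1\theta^2-C_3C_5(1/k+s)\big)|t|+C_5\|z\|_\infty.
\]
Since $s=\theta/\sqrt k$, this is a norm for small $\theta$ and large $k$, and it is allowed by \eqref{eq:where}. If $\theta\to0$ and $k\to\infty$, then \eqref{eq:upper} shows that $F$ tends to $|t|+C_5\|z\|_\infty$.

Both limits are piecewise linear norms, and the convergence is uniform over all pieces. By upper semicontinuity there is $\delta>0$ such that, for small $\theta$ and $k\notin[\delta,1/\delta]$, one of the two choices gives $\oZ[F]\leq c\,\varepsilon$. In this range, \eqref{eq:number} and \eqref{eq:packed} give $\Psi[f]\leq\varepsilon\max\{s,\sigma\}^{n-1}$. For $k\in[\delta,1/\delta]$ we use that $\oZ[F]$ is bounded and that $\max\{s,\sigma\}\leq\min\{s,\sigma\}/\delta$.
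\end{proof}

\subsection{Covering}
Let $L$ be as in Proposition~\ref{prop:flat}, with the notation of Section~\ref{se:macbeath}. In the rest of this section, constants depend only on $n$ and $L$, and not on $\eta$. Put
\[
r=\frac1{1000\,n}\qquad\text{and}\qquad\tau=\frac r{20\,n}.
\]
Choose a maximal family $x_1,\ldots,x_m\in\bd L$ for which the sets $x_i+\tau A(x_i)$ are pairwise disjoint. It is finite because $A(x)\supseteq\eta(L\cap-L)$. We abbreviate $A(x_i)$ to $A_i$ and the subscript $x_i$ to $i$. Call $i$ and $j$ \emph{neighbors} if $U_i(2r)$ meets $U_j(2r)$.

\begin{lemma}
\label{le:cover}
The cones $U_i(r)$ cover $\Rn\setminus\{0\}$. Each index has at most $(2/\tau)^n$ neighbors. If $i$ and $j$ are neighbors, then
\[
A_i\subseteq2A_j,\qquad x_i-x_j\in12rA_j,\qquad U_i(2r)\subseteq U_j(\tfrac12).
\]
\end{lemma}
\begin{proof}
For $y\in\bd L$, the set $y+\tau A(y)$ meets some $x_i+\tau A_i$. Applying \eqref{eq:compare} at a common point gives $A(y)\subseteq2A_i$. Hence $y\in x_i+3\tau A_i$, which lies in $U_i(r)$ by \eqref{eq:cones}.

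If $i$ and $j$ are neighbors, then $x_i+4rA_i$ meets $x_j+4rA_j$ by \eqref{eq:cones}. The first two relations follow from \eqref{eq:compare} as before. The third follows from \eqref{eq:cones}, since $U_i(2r)\cap\bd L\subset x_j+20rA_j$. Finally, the sets $x_j+\frac\tau2A_i$, where $j$ runs through the neighbors of $i$, are disjoint subsets of $x_i+A_i$. Comparing volumes bounds their number.
\end{proof}

Choose $T_i\in\SLn$ with $T_ix_i=e_n$ and $T_iW_i=[-s_i,s_i]^{n-1}\times\{0\}$. This determines $s_i>0$, and we put $\sigma_i=\eta/s_i$. By \eqref{eq:shape}, $s_i^{n-1}$ is comparable to $V_n(A_i)/\eta$, and $\sigma_i^{n-1}$ is comparable to $\eta^n/V_n(A_i)$.

Volume-sensitive estimates related to the second sum below appear in \cite{aafm}. We use the logarithm of the polar volume, known as the universal barrier \cite{nesterov_nemirovskii}.

\begin{lemma}
\label{le:sums}
The sums $\sum_is_i^{n-1}$ and $\sum_i\sigma_i^{n-1}$ are bounded independently of $\eta$, and
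\[
\lim_{\eta\to0^+}\sum\nolimits_i\min\{s_i,\sigma_i\}^{n-1}=0.
\]
\end{lemma}
\begin{proof}
The disjoint sets $x_i+\tau A_i$ lie in the shell $\{|g-1|\leq\eta\}$, whose volume is $O(\eta)$. This bounds the first sum.

For the second, let $\Phi(x)=\log V_n(D(x))$ on the interior of $L_\eta$, where $D(x)=(L_\eta-x)^\circ$. Differentiate
\[
V_n(D(x))=\frac1n\int_{\mathbb S^{n-1}}\big(h_{L_\eta}(u)-\langle x,u\rangle\big)^{-n}\d\hm^{n-1}(u).
\]
With $y$ uniformly distributed in $D(x)$, we obtain $\nabla\Phi=(n+1)\,\mathbb Ey$ and
\[
\mathrm D^2\Phi=(n+1)(n+2)\,\mathbb E(y\otimes y)-(n+1)^2\,\mathbb Ey\otimes\mathbb Ey\geq\mathbb E(y\otimes y).
\]
Among sets of given volume, centered ellipsoids minimize $\det\mathbb E(y\otimes y)$. So this determinant is at least a constant times $V_n(D(x))^2$. Moreover, $A(x)^\circ\subseteq D(x)-D(x)$. The difference body inequality and the lower bound for the volume product from John's theorem now give
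\[
\det\mathrm D^2\Phi(x)\geq c\,V_n(A(x))^{-2}.
\]
On $x_i+\tau A_i$ we have $\frac12A_i\subseteq A(x)\subseteq2A_i$. Since $D(x)\subseteq A(x)^\circ$, it follows that $|\nabla\Phi|=O(1/\eta)$ there. As $\nabla\Phi$ is injective,
\[
\sum_i\frac1{V_n(A_i)}\leq c'\sum_i\int_{x_i+\tau A_i}\det\mathrm D^2\Phi(x)\d x=O(\eta^{-n}).
\]
This bounds the second sum.

For the limit, put $\omega_\eta(y)=\min\{1,\eta^{n+1}V_n(A(y))^{-2}\}$ for $y\in\bd L$. The $i$th summand is comparable to $\omega_\eta(x_i)V_n(A_i)/\eta$. For $p\in x_i+\tau A_i$, the point $p/g(p)$ lies in $U_i(r)\cap\bd L$. By \eqref{eq:cones} and \eqref{eq:compare}, $\omega_\eta(p/g(p))$ is then comparable to $\omega_\eta(x_i)$. Hence the sum is at most a constant times
\begin{equation}
\label{eq:omega}
\frac1\eta\int_{\{|g-1|\leq\eta\}}\omega_\eta\big(p/g(p)\big)\d p\leq c''\int_{\bd L}\omega_\eta\d\hm^{n-1}.
\end{equation}
By assumption, almost every $y\in\bd L$ is the midpoint of a segment $[y-a,y+a]\subset L$ with $a\neq0$, and then $a\in\xi_y^\perp$. By Aleksandrov's differentiability theorem, almost every $y$ also lies on the boundary of a ball contained in $L$. For such $y$, the set $A(y)$ contains $\pm a$, $\pm\eta y$, and a centered ball in $\xi_y^\perp$ of radius $c_y\sqrt\eta$. Thus $V_n(A(y))\geq c_y'\eta^{n/2}$ with $c_y'>0$, and $\omega_\eta(y)\to0$. By dominated convergence, \eqref{eq:omega} tends to zero.
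\end{proof}

\subsection{Proof of Proposition~\ref{prop:flat}}
For each $i$, in the coordinates $tx_i+z$, define
\[
\rho_i^0=(1-4r\eta)\,t+4\eta\|z\|_i\qquad\text{and}\qquad\rho_i=\max\{\rho_i^0,\Lambda_i(2\|z\|_i-t)\}.
\]
Here $\Lambda_i$ is so large that $\Lambda_i(2\|z\|_i-t)\geq g$ wherever $\|z\|_i\geq t$. By \eqref{eq:gauge},
\begin{equation}
\label{eq:tent}
\rho_i<g\ \text{ on }U_i(r),\qquad\rho_i\geq g\ \text{ outside }U_i(2r),\qquad\rho_i=\rho_i^0\ \text{ on }U_i(\tfrac12).
\end{equation}
Thus $R_i=\{\rho_i\leq1\}$ belongs to $\Po$. By Lemma~\ref{le:cover}, the interiors of the $R_i$ cover $L$. Choose a polytope $Q$ with $L\subseteq Q\subseteq\bigcup_iR_i$, and $P\in\Po$ contained in $L$ and in every $R_i$. Apply inclusion--exclusion to the valuation $S\mapsto\Psi(P\vee(L\cap S))$ on polytopes and to $Q=\bigcup_i(Q\cap R_i)$. With $R_I=\bigcap_{j\in I}R_j$, this gives
\begin{equation}
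\label{eq:ie}
\Psi(L)=\sum_{I\neq\emptyset}(-1)^{|I|-1}\Psi(L\cap R_I).
\end{equation}

Terms with $R_I\subseteq L$ vanish, since $R_I$ is a polytope. For any other $I$, fix $i\in I$. By \eqref{eq:tent}, all elements of $I$ are neighbors of $i$. We claim that the gauge of $T_i(L\cap R_I)$ is an $(s_i,\sigma_i)$-piece, for a constant $C$ independent of $\eta$.

Put $U=U_i(2r)$. Let $g'$ be the supremum of the linear functions that support $g$ at points of $U$, and set
\[
\rho=\max\nolimits_{j\in I}\rho_j,\qquad f=g\vee\rho,\qquad\rho'=\max\nolimits_{j\in I}\rho_j^0,\qquad f'=g'\vee\rho'.
\]
Then $f$ is the gauge of $L\cap R_I$. By Lemma~\ref{le:cover} and \eqref{eq:tent}, we have $\rho'=\rho$ and $f'=f$ on $U$, and $f=\rho$ outside $U$.

The convex function $z\mapsto g(x_i+z)$ takes values in $[1,1+\eta]$ on $W_i$ and equals $1$ at $0$. So every linear function $\alpha t+\langle\zeta,z\rangle$ in the definition of $g'$ satisfies
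\begin{equation}
\label{eq:slopes}
|\langle\zeta,z\rangle|\leq2\eta\|z\|_i\qquad\text{and}\qquad1-4r\eta\leq\alpha\leq1.
\end{equation}
Such a function is at most $\rho_i^0$ where $t\leq0$, and also where $\|z\|_i\geq2rt\geq0$. Hence $f'=\rho'$ outside $U$, and (P1) holds.

Each linear function $\ell$ in the definition of $\rho_j^0$ has $\ell(x_j)=1-4r\eta$, and $|\ell|\leq9n\eta$ on $A_j$ by \eqref{eq:shape}. For $j\in I$, Lemma~\ref{le:cover} then gives $|\ell(x_i)-1|\leq10n\eta$ and $|\ell|\leq18n\eta$ on $W_i$. Together with \eqref{eq:slopes}, this is (P2) after applying $T_i$. Finally, $T_iU=\{\|z\|_\infty<2rs_it\}$, and $s_i$ and $\sigma_i$ are bounded by Lemma~\ref{le:sums}. The claim follows.

By Lemma~\ref{le:cover}, each $i$ belongs to a bounded number of sets $I$ with $R_I\not\subseteq L$. For $\eta\leq\eta_\varepsilon$, \eqref{eq:ie} and Lemma~\ref{le:packing} therefore give
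\[
|\Psi(L)|\leq C'\sum\nolimits_i\Big(\varepsilon\,(s_i^{n-1}+\sigma_i^{n-1})+c_\varepsilon\min\{s_i,\sigma_i\}^{n-1}\Big),
\]
with $C'$ depending only on $n$. Let $\eta\to0^+$ and then $\varepsilon\to0^+$. By Lemma~\ref{le:sums}, $\Psi(L)=0$.\qed

\section{Characterization}
\label{se:char}

\subsection{Proof of Theorem~\ref{thm:main}}
The listed functionals are upper semicontinuous, $\SLn$ invariant valuations on $\Ko$, and hence on $\Ke$.

Conversely, let $\oZ$ be such a valuation on $\Ke$. Its restriction to $\Pe$ is Borel measurable. By Theorem~\ref{thm:poly}, we may subtract a continuous valuation $c_0+c_1V_n(K)+c_2V_n(K^\circ)$ and assume that $\oZ$ vanishes on $\Pe$. We are then in the setting of Section~\ref{se:flat}. By Theorem~\ref{thm:lr}, it suffices to show that $\Psi=\widehat{\oZ}$ is upper semicontinuous on $\Ko$.

Let $K_l\to K$ in $\Ko$. Choose $P\in\Pe$ contained in $K$ and in every $K_l$, and $\delta>0$ with $\delta B^n\subseteq P$. Put
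\[
\oY(M)=\Psi(P\vee M)
\]
for $M\in\Kn$, and $\oY(\emptyset)=0$. This is a valuation. Every extreme point of $P\vee M$ is an extreme point of $P$ or of $M$. If $\dim M<n$, these points form an $\hm^{n-1}$ null set, and Proposition~\ref{prop:flat} gives $\oY(M)=0$.

Take a cube containing all $K_l$ and $K$, and divide it by a grid into cubes $Q$ of diameter at most $2\delta$. Cutting along the grid hyperplanes one after another, we obtain
\begin{equation}
\label{eq:cubes}
\Psi(K_l)=\oY(K_l)=\sum\nolimits_Q\oY(K_l\cap Q),
\end{equation}
and likewise for $K$. For $M\subseteq Q$ we have $h_M(u)+h_{-M}(u)\leq2\delta|u|$, and so $h_M\wedge h_{-M}\leq h_P$. Hence $h_{P\vee M}\wedge h_{P\vee-M}=h_P$. Since $\Psi$ is an even valuation,
\[
2\oY(M)=\oZ(P\vee M\vee-M).
\]
Thus $\oY$ is upper semicontinuous on the convex subsets of each $Q$.

If the interiors of $K$ and $Q$ meet, then $K_l\cap Q\to K\cap Q$. Otherwise $K\cap Q$ is empty or lower-dimensional and contains every subsequential limit of $K_l\cap Q$, so $\oY$ vanishes on it and on all these limits. In both cases
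\[
\limsup_{l\to\infty}\oY(K_l\cap Q)\leq\oY(K\cap Q).
\]
By \eqref{eq:cubes}, $\limsup_{l\to\infty}\Psi(K_l)\leq\Psi(K)$.\qed

\subsection{Translations}
The obstruction to translation invariance of the extension is a vector-valued valuation.

\begin{proposition}
\label{prop:affine}
Let $\oZ\colon\Kc\to\R$ be a continuous, translation invariant valuation, and let $\Psi$ be the even extension to $\Ko$ of its restriction to $\Ke$. There is a unique continuous valuation $\oz\colon\Ko\to\Rn$ such that
\[
\Psi(K+x)=\Psi(K)+\langle\oz(K),x\rangle\qquad\text{and}\qquad\oz(K+x)=\oz(K)
\]
whenever $K,K+x\in\Ko$.
\end{proposition}
\begin{proof}
For $M\in\Ke$ and $v\in\Rn$, the sets $M+[-2v,0]$ and $M+[0,2v]$ have union $M+[-2v,2v]$ and intersection $M$. Both are translates of $M+[-v,v]$. Therefore
\begin{equation}
\label{eq:second}
\Psi(M)-2\Psi(M+[-v,v])+\Psi(M+[-2v,2v])=0.
\end{equation}
The left side is an even valuation of $M\in\Ko$. By the uniqueness in Theorem~\ref{thm:ext}, \eqref{eq:second} holds for all $M\in\Ko$.

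Let $K\in\Ko$, and let $v$ be so small that $K\pm3v\in\Ko$. For $-3\leq a\leq b\leq3$ put $F(a,b)=\Psi(K+[av,bv])$. The valuation property gives $F(a,b)=p(a)+q(b)$, where $p(a)=F(a,a)-F(-3,a)$ and $q(b)=F(-3,b)$. Write $\partial^2p(i)=p(i-1)-2p(i)+p(i+1)$. Applying \eqref{eq:second} to $M=K+[(i+1)v,(j-1)v]$ shows that
\[
\partial^2p(i)+\partial^2q(j)=0\qquad\text{if }-2\leq i,j\leq2\text{ and }j-i\geq2.
\]
Hence $\partial^2p(0)=-\partial^2q(2)=\partial^2p(-2)=-\partial^2q(0)$. This says that
\[
\Psi(K-v)-2\Psi(K)+\Psi(K+v)=0.
\]
So the continuous function $x\mapsto\Psi(K+x)$ is locally midpoint affine on its open convex domain, and therefore affine. Let $\oz(K)$ be its gradient. The coordinates of $\oz(K)$ are difference quotients of $\Psi$, which gives the remaining assertions.
\end{proof}

\begin{remark}
\label{re:translation}
The valuation $\oz$ can be non-zero. With $\Theta_{n-1}$ the support measure of order $n-1$ \cite[Section 4.2]{schneider}, the map $\Psi(K)=\int x_1u_1^3\d\Theta_{n-1}(K,(x,u))$ is a continuous, even valuation on $\Kn$. It satisfies
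\[
\Psi(K+y)-\Psi(K)=y_1\int_{\mathbb S^{n-1}}u_1^3\d S_{n-1}(K,u),
\]
where $S_{n-1}(K,\cdot)$ is the surface area measure. The integral vanishes for $K\in\Kc$. By Minkowski's existence theorem, it does not vanish for all $K\in\Ko$. So $\Psi$ is translation invariant on $\Kc$ but not on $\Ko$. Its restriction to $\Kc$ has no extension to a translation invariant valuation on $\Kn$, because by Theorem~\ref{thm:ext} the even part of such an extension would equal $\Psi$ on $\Ko$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:euclid}}
The intrinsic volumes have the stated properties. Conversely, let $\oZ$ be as in the theorem, and take $\Psi$ and $\oz$ from Proposition~\ref{prop:affine}. By uniqueness, $\Psi$ is $\SOn$ invariant and $\oz$ is $\SOn$ equivariant.

For $\varepsilon>0$ and $K\in\Kn$ put $\oz_\varepsilon(K)=\oz(K-y+\varepsilon B^n)$, where $y\in K$. This does not depend on $y$. The map $\oz_\varepsilon$ is continuous, translation invariant, and $\SOn$ equivariant. It is a valuation, as one sees by taking $y\in K\cap L$ in \eqref{eq:val}. By Theorem~\ref{thm:hadwiger}, $\oz_\varepsilon=0$. Letting $\varepsilon\to0^+$ gives $\oz=0$.

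Consequently $\Psi_\varepsilon(K)=\Psi(K-y+\varepsilon B^n)$ is also independent of $y\in K$. By Theorem~\ref{thm:hadwiger}, it lies in the span of $V_0,\ldots,V_n$. This space is finite-dimensional and $\Psi_\varepsilon\to\Psi$ pointwise on $\Ko$, so $\Psi$ is a linear combination of intrinsic volumes. Since the translates of the bodies in $\Ke$ are dense in $\Kc$, the same combination represents $\oZ$.\qed

\end{document}
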